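# Pinned Wiener measure on loop groups: spectral gap, Talagrand's inequality, and failure of the logarithmic Sobolev inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1991 Gross proved a logarithmic Sobolev inequality with an added potential for the Brownian bridge on a compact Lie group. For simply connected groups it has remained open whether the potential can be removed, and whether there is a spectral gap. We show that the spectral gap exists, that Talagrand's transportation inequality holds, and that the logarithmic Sobolev inequality without potential is false. More precisely, the spectral profile at small mass $v$ has exact order $\sqrt{\log(1/v)}\,\log\log(1/v)$. Our proof of Talagrand's inequality uses the isoperimetric Harnack inequality of Bakry, Gentil and Ledoux, which we establish for the mutually singular bridge measures and Wiener measure.

## 1. Introduction

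### 1.1. Setting

Let $G\neq\{e\}$ be a compact, connected, simply connected Lie group of dimension $d$, realized as a group of unitary matrices. Fix any Ad-invariant inner product on its Lie algebra $\mathfrak g$, and write $|y|=d_G(e,y)$. Let $p_t$ be the heat kernel of $\frac12\Delta$ based at $e$.

Let $\mathcal P$ be the group of continuous paths $\gamma:[0,1]\to G$ with $\gamma_0=e$. Let $P$ be Wiener measure on $\mathcal P$, and $\mu_x$ the law of the Brownian bridge from $e$ to $x$. Thus $\mu_e$ is pinned Wiener measure on the based loop group. Other time horizons are covered by rescaling the inner product.

Let $H$ be the space of paths $h:[0,1]\to\mathfrak g$ with $h_0=0$ and $\|h\|^2=\int_0^1|\dot h|^2<\infty$. Put $H_0=\{h\in H:h_1=0\}$. For a smooth cylinder function $f$, set
$$\partial_hf(\gamma)=\tfrac{d}{d\varepsilon}\big|_{\varepsilon=0}f(e^{\varepsilon h}\gamma)=\langle Df,h\rangle ,$$
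and let $\nabla f$ be the projection of $Df$ onto $H_0$. Gross's form
$$\mathcal E_x(f)=\int|\nabla f|^2\,d\mu_x$$
is closable. Its closure is a local Dirichlet form with domain $\mathbb D_x$ [G1, A2].

The Cameron–Martin distance is
$$\rho(\gamma,\gamma')=\Big(\int_0^1|\dot k_t|^2dt\Big)^{1/2},\qquad k=\gamma'\gamma^{-1},$$
with value $\infty$ if $k$ does not have finite energy. We write $W_2$ for the associated Wasserstein distance, and
$$A^r=\{\gamma':\rho(\gamma,\gamma')\le r\text{ for some }\gamma\in A\}.$$

### 1.2. Previous results

- Gross [G1] proved $\operatorname{Ent}_{\mu_e}(f^2)\le C\mathcal E_e(f)+\int Vf^2d\mu_e$. The potential $V$ is unbounded, and quadratic in $\int_0^1\circ d\gamma\,\gamma^{-1}$. He proved irreducibility of the form in [G2].
- Driver and Lohrenz [DL] proved a logarithmic Sobolev inequality without potential for a different measure, the heat kernel measure on the loop group. Fang and Shao [FS] proved Talagrand's inequality for that measure and for $P$.
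- Gong, Röckner and Wu [GRW] obtained a spectral gap after reweighting the bridge measure by a ground state. For bridge measures on compact manifolds, weak Poincaré inequalities are known [A1, RW, CLW2].
- For the Levi-Civita gradient, Eberle [E] found compact simply connected manifolds whose loop spaces have no spectral gap. Chen, Li and Wu [CLW1] proved a gap over hyperbolic space.
- Aida [A2] recently determined semiclassical asymptotics of low-lying Dirichlet eigenvalues of $\mathcal E_x$, on domains containing finitely many geodesics.

Driver's survey [D] records as open both the spectral gap problem on loop spaces and the question of whether Gross's potential is needed. To my knowledge, neither question had been decided for $\mu_e$ on any group $G$ as above.

### 1.3. New results

All constants depend only on $G$ and its metric. In particular, they do not depend on $x$. Let $\Phi$ be the standard normal distribution function.

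**Theorem 1 (isoperimetric Harnack inequality).** *There is $r_*<\infty$ such that for all $\nu,\nu'\in\{P\}\cup\{\mu_x:x\in G\}$, all closed $A\subset\mathcal P$ and all $r\ge0$,*
$$\Phi^{-1}\big(\nu'(A^{r_*+r})\big)\ \ge\ \Phi^{-1}\big(\nu(A)\big)+r .$$

By Strassen's theorem, Brownian motion and the bridge can therefore be coupled at Cameron–Martin distance at most $r_*$ almost surely. This is false on $\mathbb R^d$.

**Theorem 2 (spectral gap and Talagrand's inequality).** *There are $C_P,C_T<\infty$ such that, for every $x\in G$:*

*(a) $\operatorname{Var}_{\mu_x}(f)\le C_P\,\mathcal E_x(f)$ for all $f\in\mathbb D_x$;*

*(b) $W_2^2(f\mu_x,\mu_x)\le C_T\int f\log f\,d\mu_x$ for all probability densities $f$.*

Define the spectral profile by
$$\Lambda_x(v)=\inf\big\{\mathcal E_x(f):\ f\in\mathbb D_x,\ \|f\|_2=1,\ \mu_x(f\ne0)\le v\big\}.$$

**Theorem 3 (sharp profile).** *For $x\in G$, $0<v\le\frac12$ and $L=\log(1/v)$,*
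$$c\sqrt L\,\log(2+L)\ \le\ \Lambda_x(v)\ \le\ C\sqrt L\,\log(2+L).$$
*Consequently, no inequality $\operatorname{Ent}_{\mu_x}(f^2)\le A\,\mathcal E_x(f)+B\|f\|_2^2$ holds with finite constants $A,B$.*

The last assertion follows from Jensen's inequality in the form
$$\operatorname{Ent}_{\mu_x}(f^2)\ge\|f\|_2^2\log(1/v)\qquad\text{if }\mu_x(f\ne0)\le v.\tag{1}$$
Indeed, such an inequality would give $L\le A\Lambda_x(v)+B$.

These results concern Gross's gradient. We make no claim about the Levi-Civita gradient.

### 1.4. Method

Bakry, Gentil and Ledoux [BGL, §§2–3] compare two heat kernel measures in two steps. They first show that the two masses of a set differ by a bounded amount *in the scale $\Phi^{-1}$*. They then use Gaussian isoperimetry to pay for that difference by enlarging the set. Both steps come from a curvature bound.

We apply this scheme to bridges, obtaining the first step from the many geodesics that join two points of $G$. This proves Theorem 1, which controls transport over large distances.

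Small distances require the spectral gap. Its main new ingredient is a Hardy inequality, obtained from two-spheres of closed geodesics (Section 4). A Hopf–Lax interpolation, as in [BGL, §1], then combines the two scales to give Theorem 2(b). The upper bound in Theorem 3 comes from test functions concentrated near long geodesics.

## 2. Preliminaries

We use the standard estimates [H, Ch. 5], valid for $0<t\le1$:
$$ct^{-d/2}e^{-C|y|^2/t}\le p_t(y)\le Ct^{-d/2}e^{-c|y|^2/t},\qquad |\nabla\log p_t(y)|^2\le C\Big(\frac{|y|^2}{t^2}+\frac1t\Big).\tag{2}$$
Put $\bar\mu_x=p_1(x)\mu_x$, so that $P=\int_G\bar\mu_x\,dx$. Let $\mathbb D_x^4$ be the closure of the cylinder functions in the norm $\|f\|_4+\|\nabla f\|_4$.

### 2.1. Stochastic integrals and shifts

Define
$$\beta_t=\int_0^t\circ d\gamma\,\gamma^{-1},\qquad b_t=\int_0^t\gamma^{-1}\circ d\gamma,\qquad \beta_*=\sup_{t\le1}|\beta_t| .$$
Under $P$, both $\beta$ and $b$ are Brownian motions in $\mathfrak g$. For $\eta\in\mathfrak g$, put
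$$(\mathsf L_\eta\gamma)_t=e^{t\eta}\gamma_t,\qquad(\mathsf R_\eta\gamma)_t=\gamma_te^{t\eta},\qquad \Psi_t(\eta)=\int_0^te^{s\operatorname{ad}\eta}ds .$$
Recall that
$$\tfrac d{d\varepsilon}\big|_{\varepsilon=0}\,e^{t(\eta+\varepsilon v)}e^{-t\eta}=\Psi_t(\eta)v.\tag{3}$$

The next lemma is standard [MM, G1, A2]. We recall the argument to show that it is uniform in $x$.

**Lemma 4.**

(a) $\int(e^{c\beta_*^2}+e^{c|b_1|^2})\,d\mu_x\le C$.

(b) *The components of $\beta_1$ and $b_1$ lie in $\mathbb D_x^4$. For $h\in H_0$,*
$$\partial_h\beta_1=-\int_0^1[\dot h_t,\beta_t]\,dt,\qquad \partial_hb_1=\int_0^1\operatorname{Ad}_{\gamma_t^{-1}}\dot h_t\,dt .$$
*In particular, $|\nabla\beta_1|\le C\beta_*$.*

(c) *For measurable $F\ge0$,*
$$\int F\,d\bar\mu_{e^\eta x}=\int (F\circ\mathsf L_\eta)\,e^{-\langle\eta,\beta_1\rangle-|\eta|^2/2}\,d\bar\mu_x,$$
*and $\langle\eta,\beta_1\circ\mathsf L_\eta\rangle=\langle\eta,\beta_1\rangle+|\eta|^2$ holds $\mu_x$-a.s. The same is true with $(\mathsf R_\eta,b_1,xe^\eta)$ in place of $(\mathsf L_\eta,\beta_1,e^\eta x)$.*

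*Proof.* Let $\ell:G\to\mathfrak g$ be smooth, conjugation-equivariant and equal to $\log$ near $e$, with $\ell(y^{-1})=-\ell(y)$. Consider the dyadic Riemann sums
$$\sum_i\ell(\gamma_{t_i}\gamma_{t_{i-1}}^{-1}),\qquad \sum_i\ell(\gamma_{t_{i-1}}^{-1}\gamma_{t_i}).$$
Under $P$ their partial sums converge to $\beta$ and $b$, uniformly in time and in every $L^q$, $q<\infty$. Their exponential moments are bounded uniformly in the partition, because the summands are independent, symmetric and sub-Gaussian at scale $\sqrt{t_i-t_{i-1}}$.

Under $\mu_x$, the process of left or right increments over either half of $[0,1]$ has density at most $\sup p_{1/2}/\inf p_1$ with respect to its law under $P$. So these statements hold under $\mu_x$, uniformly in $x$. The same comparison gives (a).

Put $\varepsilon_i=d_G(\gamma_{t_{i-1}},\gamma_{t_i})$ and $\Delta_ih=h_{t_i}-h_{t_{i-1}}$. The derivatives of the two summands along $h$ are
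$$[h_{t_{i-1}},\ell(\gamma_{t_i}\gamma_{t_{i-1}}^{-1})]+(I+O(\varepsilon_i))\Delta_ih\qquad\text{and}\qquad(\operatorname{Ad}_{\gamma_{t_{i-1}}^{-1}}+O(\varepsilon_i))\Delta_ih .$$
The errors sum to $O(\max_i\varepsilon_i)\|h\|$. Summation by parts gives (b).

For (c), under $P$ we have $d(\beta\circ\mathsf L_\eta)=e^{t\operatorname{ad}\eta}(d\beta+\eta\,dt)$. Let $F$ be a cylinder function and $\varphi$ bounded and Lipschitz. Girsanov's theorem gives, for almost every $x$,
$$\int F\,\varphi(\langle\eta,\beta_1\rangle)\,d\bar\mu_{e^\eta x}=\int (F\circ\mathsf L_\eta)\,\varphi(\langle\eta,\beta_1\rangle+|\eta|^2)\,e^{-\langle\eta,\beta_1\rangle-|\eta|^2/2}d\bar\mu_x .$$
Both sides are uniform limits of the same expressions with Riemann sums, so they are continuous in $x$. The identity thus holds for every $x$, which gives both claims. Right shifts are treated in the same way. ∎

By (a) and the entropy inequality,
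$$\int g^2(\beta_*^2+|b_1|^2)\,d\mu_x\le C\big(\operatorname{Ent}_{\mu_x}(g^2)+\|g\|_2^2\big).\tag{4}$$

### 2.2. Discretization

For $N=2^n$, let $\pi_N(\gamma)=(z_1,\dots,z_N)$, where $z_i=\gamma_{(i-1)/N}^{-1}\gamma_{i/N}$. Let $M_N$ be $G^N$ with $N$ times the product metric tensor. By bi-invariance, the distance between $\pi_N\gamma$ and $\pi_N\gamma'$ is
$$\rho_N(\gamma,\gamma')=\Big(N\sum_id_G(k_{(i-1)/N},k_{i/N})^2\Big)^{1/2},\qquad k=\gamma'\gamma^{-1}.$$
Hence $\rho_N\uparrow\rho$. The set $\mathcal K_r=\{k:\rho(e,k)\le r\}$ is compact, and $A^r=\mathcal K_rA$. So $A^r$ is compact, closed or open whenever $A$ is.

The differential of $\pi_N$ maps the piecewise linear elements of $H$ isometrically onto the tangent space of $M_N$. For functions of $\pi_N$, therefore, $|Df|$ is the length of the Riemannian gradient on $M_N$. Likewise, $|\nabla f|$ is the length of the gradient on the compact connected submanifold $M_{N,x}=\{z_1\cdots z_N=x\}$.

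The manifold $M_N$ has nonnegative Ricci curvature. The image of $P$ under $\pi_N$ is its heat kernel measure at time $1$ for $\frac12\Delta$. Such a measure satisfies the Poincaré, logarithmic Sobolev and isoperimetric inequalities with the standard Gaussian constants ([BL]; [BGL, (18)]). The same holds for any partition of $[0,1]$. Thus, for Lipschitz cylinder functions $F$,
$$\operatorname{Var}_P(F)\le\int|DF|^2dP,\qquad\operatorname{Ent}_P(F^2)\le2\int|DF|^2dP.\tag{5}$$
For compact $A$, the sets $\{\rho_N(\cdot,A)\le r\}$ decrease to $A^r$. Therefore
$$\Phi^{-1}(P(A^r))\ge\Phi^{-1}(P(A))+r.\tag{6}$$

## 3. Proof of Theorem 1

**Step 1: a multiplicative comparison.** Given $x,y\in G$, choose a maximal torus containing $xy^{-1}$. In its Lie algebra, the solutions of $e^\eta=xy^{-1}$ form a translate of a full-rank lattice. Hence $0=\sum_j\lambda_j\eta_j$ is a convex combination of solutions with $|\eta_j|\le r_0$. Since maximal tori are conjugate, $r_0$ does not depend on $x,y$.

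Let $A$ be open or closed. As $\rho(\gamma,\mathsf L_\eta\gamma)=|\eta|$, Lemma 4(c) gives
$$\bar\mu_x(A^{r_0})\ge e^{-r_0^2/2}\int_Ae^{-\langle\eta_j,\beta_1\rangle}d\bar\mu_y\qquad\text{for each }j.$$
By convexity, $\sum_j\lambda_je^{-\langle\eta_j,\beta_1\rangle}\ge1$. So $\mu_y(A)\le K\mu_x(A^{r_0})$ for a constant $K\geq1$. Averaging over either endpoint against $p_1$, we get
$$\mu_x(A)\le KP(A^{r_0}),\qquad P(A)\le K\mu_x(A^{r_0})\qquad\text{for all }x.\tag{7}$$

**Step 2: comparison in the scale $\Phi^{-1}$.** Let $A$ be compact, $s=\mu_x(A)$ and $s'=P(A^{r_0})$. The first inequality in (7) gives $s\le Ks'$. Apply the second to the complement of $A^{r_0}$, whose $r_0$-enlargement misses $A$. This gives $1-s'\le K(1-s)$. We claim that
$$\Phi^{-1}(s)\le\Phi^{-1}(s')+4\log K.\tag{8}$$
This is trivial if $s=0$ or $s'=1$. Otherwise $s,s'\in(0,1)$ and $\frac s{1-s}\le K^2\frac{s'}{1-s'}$. Concavity and symmetry of $\Phi'\circ\Phi^{-1}$ give
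$$\Big(\log\frac{\Phi}{1-\Phi}\Big)'=\frac{\Phi'}{\Phi(1-\Phi)}\ge\frac12 ,$$
and (8) follows.

**Step 3: enlarging the set.** Put $r_1=r_0+4\log K$. By (6) and (8), $\mu_x(A)\le P(A^{r_1})$ for compact $A$. By inner regularity, this also holds for open and closed $A$. Applying it to the complement of $A^{r_1}$ gives $P(A)\le\mu_x(A^{r_1})$.

Consequently, for compact $A$ and $\nu,\nu'$ as in the theorem,
$$\Phi^{-1}\big(\nu'(A^{2r_1+r})\big)\ge\Phi^{-1}\big(P(A^{r_1+r})\big)\ge\Phi^{-1}\big(P(A^{r_1})\big)+r\ge\Phi^{-1}(\nu(A))+r.$$
Take $r_*=2r_1$. Inner regularity extends the result to closed sets. ∎

In Sections 4–7 we fix $x$ and drop it from $\mu_x,\mathcal E_x,\mathbb D_x,\Lambda_x$.

## 4. A Hardy inequality from spheres of geodesics

**Proposition 5.** *For all $f\in\mathbb D$,*
$$\int f^2\,|\beta_1|\log(2+|\beta_1|)\,d\mu\le C\big(\mathcal E(f)+\|f\|_2^2\big).$$

*Proof.* **Step 1: an inequality on the two-sphere.** Let $S$ be the unit sphere of a three-dimensional Euclidean space, with uniform probability measure $d\theta$. Let $u$ be the restriction to $S$ of a linear function. We claim that, for smooth $\phi$,
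$$\int_S\phi^2(u_+-1)\,e^{-u}d\theta\le\int_S|\nabla_S\phi|^2e^{-u}d\theta.\tag{9}$$
Let $\mathcal L=\Delta_S-\nabla_S u\cdot\nabla_S$ and $W=1+e^u$. Since $\Delta_Su=-2u$, we have $\mathcal LW=-2ue^u$. Hence
$$-\frac{\mathcal LW}W=\frac{2ue^u}{1+e^u}\ge u_+-1 .$$
Integration by parts gives
$$\int_S\phi^2\,\frac{-\mathcal LW}{W}\,e^{-u}d\theta=\int_S\nabla_S\Big(\frac{\phi^2}W\Big)\cdot\nabla_S W\,e^{-u}d\theta\le\int_S|\nabla_S\phi|^2e^{-u}d\theta,$$
which proves (9).

**Step 2: spheres of closed geodesics.** We use families of geodesics familiar from Bott–Samelson theory [BS]. Let $\mathfrak s\cong\mathfrak{su}(2)$ be the subalgebra attached to a root of $G$, and let $S$ be its unit sphere. The inclusion of $\mathfrak s$ integrates to a homomorphism $SU(2)\to G$. Let $a$ be the norm of $\operatorname{diag}(2\pi i,-2\pi i)\in\mathfrak s$.

For $\theta\in S$ and an integer $k\ge1$, we have $e^{ak\theta}=e$. Moreover, $e^{t\operatorname{ad}(ak\theta)}$ rotates the plane $T_\theta S$ by the angle $4\pi kt$. If $v_1,v_2$ is an orthonormal basis of this plane, the paths
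$$h^{k,\theta,j}_t=\Psi_t(ak\theta)v_j\qquad(k\ge1,\ j=1,2)$$
therefore belong to $H_0$. For fixed $\theta$ they are orthonormal, by the orthogonality of Fourier modes.

Let $f$ be a cylinder function, and put $Q_{k,\theta}=\sum_{j}(\partial_{h^{k,\theta,j}}f)^2$. Bessel's inequality gives
$$\sum_{k\ge1}Q_{k,\theta}\le|\nabla f|^2.\tag{10}$$
Fix $\gamma$ and $k$, and apply (9) to
$$u(\theta)=ak\langle\theta,\beta_1(\gamma)\rangle,\qquad\phi(\theta)=f(\mathsf L_{ak\theta}\gamma).$$
By (3), $|\nabla_S\phi(\theta)|^2=a^2k^2Q_{k,\theta}(\mathsf L_{ak\theta}\gamma)$. Multiply by $e^{-a^2k^2/2}$, integrate against $\mu(d\gamma)$, and use Lemma 4(c) for each $\theta$. The result is
$$\int_S\!\int f^2\big[(ak\langle\theta,\beta_1\rangle-a^2k^2)_+-1\big]d\mu\,d\theta\le a^2k^2\int_S\!\int Q_{k,\theta}\,d\mu\,d\theta .$$

**Step 3: summation.** Divide by $a^2k^2$, sum over $k$, and use (10):
$$\int f^2\,U_{\mathfrak s}(\beta_1)\,d\mu\le\mathcal E(f)+\frac{\pi^2}{6a^2}\|f\|_2^2,\qquad U_{\mathfrak s}(\xi)=\int_S\sum_{k\ge1}\Big(\frac{\langle\theta,\xi\rangle}{ak}-1\Big)_+d\theta .$$
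Let $\xi_{\mathfrak s}$ be the projection of $\xi$ onto $\mathfrak s$, and put $r=|\xi_{\mathfrak s}|/(2a)$. On a quarter of $S$ we have $\langle\theta,\xi\rangle\ge ar$. For $r\ge1$ this gives
$$U_{\mathfrak s}(\xi)\ge\tfrac14\sum_{k\le r}(r/k-1)\ge\tfrac14(r\log r-r).$$
Since $G$ is semisimple, the finitely many root subalgebras of a fixed maximal torus span $\mathfrak g$. Thus $\max_{\mathfrak s}|\xi_{\mathfrak s}|\ge c|\xi|$, and
$$\sum_{\mathfrak s}U_{\mathfrak s}(\xi)\ge c|\xi|\log(2+|\xi|)-C.$$
This proves the proposition for cylinder functions. Fatou's lemma extends it to $\mathbb D$. ∎

## 5. Two inequalities inherited from Wiener measure

Lemma 6 is a weak Poincaré inequality, in the spirit of [G2, A1, RW]. Lemma 7 is a form of Gross's inequality [G1]. We prove the versions we need, using a retraction of paths onto bridges as in [G1].

Let $\mathcal O=\{\eta\in\mathfrak g:\|\operatorname{ad}\eta\|<2\pi\}$, a bounded symmetric convex set. Because $G$ is simply connected, its cut locus coincides with its first conjugate locus [C]. Hence $\exp$ maps $\mathcal O$ diffeomorphically onto an open set of full measure.

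The Jacobian of $\exp$ is $J(\eta)=\det\Psi_1(\eta)$. Each pair of nonzero eigenvalues $\pm i\alpha$ of $\operatorname{ad}\eta$ contributes the singular value $\sin(\alpha/2)/(\alpha/2)\in(0,1)$ of $\Psi_1(\eta)$, with multiplicity two. The other singular values equal $1$. With $\kappa(\eta)=\|\Psi_1(\eta)^{-1}\|\ge1$, we obtain
$$J\kappa^2\le1,\qquad J(\eta)\le C(2\pi-\|\operatorname{ad}\eta\|)^2.\tag{11}$$
By Lemma 4(c),
$$\int F\,dP=\int_{\mathcal O}\!\int F(\mathsf L_\eta\gamma)\,w(\eta,\gamma)\,d\mu\,d\eta,\qquad w=p_1(x)J(\eta)\,e^{-\langle\eta,\beta_1\rangle-|\eta|^2/2}.\tag{12}$$

Let $f$ be a cylinder function, and let $\chi$ be Lipschitz on $G$ with compact support in $\exp\mathcal O$. Define a Lipschitz cylinder function on $\mathcal P$ by
$$F(\mathsf L_\eta\gamma)=\chi(e^\eta)f(\gamma)\qquad(\eta\in\mathcal O,\ \gamma_1=x),$$
and $F=0$ elsewhere.

Vary $\mathsf L_\eta\gamma$ in the direction $h\in H$. By (3), the resulting variations $\eta'$ of $\eta$ and $k\in H_0$ of $\gamma$ satisfy
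$$h_t=\Psi_t(\eta)\eta'+e^{t\operatorname{ad}\eta}k_t .$$
So $\eta'=\Psi_1(\eta)^{-1}h_1$ and $\|k\|\le C\kappa\|h\|$. Therefore, almost everywhere,
$$|DF|\le C\kappa\,|\chi|\,|\nabla f|+|\nabla\chi|\,|f|.\tag{13}$$

**Lemma 6.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that*
$$\operatorname{Var}_\mu(f)\le C_\varepsilon\mathcal E(f)+\varepsilon\|f\|_\infty^2\qquad\text{for all bounded }f\in\mathbb D.$$

*Proof.* Let $f$ be a cylinder function, and take
$$\chi_\delta(e^\eta)=\min\Big\{1,\Big(\frac{2\pi-\|\operatorname{ad}\eta\|}\delta-1\Big)_+\Big\}.$$
The gradient at $\eta$ of an Ad-invariant function on $\mathfrak g$ commutes with $\eta$. It is therefore fixed by $\Psi_1(\eta)$ and its transpose. So $|\nabla\chi_\delta|\le C/\delta$ almost everywhere on $G$. This gradient vanishes outside a shell in $\mathcal O$ of volume $O(\delta)$, on which $J=O(\delta^2)$. Hence $\int J|\nabla\chi_\delta|^2d\eta\to0$ as $\delta\to0$.

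Apply the Poincaré inequality in (5), use (11)–(13), and let $\delta\to0$:
$$\inf_{m\in\mathbb R}\iint(f-m)^2w\,d\mu\,d\eta\le C\int|\nabla f|^2e^{C|\beta_1|}d\mu .$$
Symmetry under $\eta\mapsto-\eta$ shows that $\int_{\mathcal O}w\,d\eta\ge c$. Thus
$$\operatorname{Var}_\mu(f)\le C\int|\nabla f|^2e^{C|\beta_1|}d\mu.\tag{14}$$
By Hölder's inequality and Lemma 4(a), (14) extends to $\mathbb D^4$.

Let $\vartheta\in C_c^\infty(\mathfrak g)$ satisfy $0\le\vartheta\le1$ and equal $1$ on the unit ball. For a cylinder function $f$ and $R\ge1$, apply (14) to $g=f\vartheta(\beta_1/R)$. By Lemma 4(a) and (b),
$$\operatorname{Var}_\mu(f)\le2\operatorname{Var}_\mu(g)+2\|f\|_\infty^2\,\mu(|\beta_1|>R)\le Ce^{CR}\mathcal E(f)+CR^{-2}\|f\|_\infty^2 .$$
Every bounded $f\in\mathbb D$ is a limit in $\mathbb D$ of cylinder functions bounded by $2\|f\|_\infty$. Taking $R$ large finishes the proof. ∎

**Lemma 7.** *There are $R_1,C_1$ such that, for $R\ge R_1$, $f\in\mathbb D$ and $f_R=f\,(1+|\beta_1|^2/R^2)^{-1/2}$,*
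$$\operatorname{Ent}_\mu(f_R^2)\le C_1\big(\mathcal E(f)+R^2\|f\|_2^2\big).$$

*Proof.* **Step 1.** Let $T\ge1$, and let $g\in\mathbb D^4$ satisfy $\|g\|_2\le1$. Suppose that $g$ and $\nabla g$ vanish on $\{|\beta_1|>T\}$. We claim that
$$\int g^2\log_+g^2\,d\mu\le C\big(\mathcal E(g)+T^2\|g\|_2^2\big).\tag{15}$$
It suffices to treat $\|g\|_2=1$.

Take $\chi(e^\eta)=\chi_0(T\eta)$, where $\chi_0$ is a fixed cutoff supported in a small ball and equal to $1$ near $0$. Put $F=\chi g$ in the coordinates (12). On $\{\eta\in\operatorname{supp}\chi_0(T\cdot),\ |\beta_1|\le T\}$ we have $w\asymp1$ and $\kappa\le C$. In particular, $Z:=\int F^2dP\asymp T^{-d}$.

The logarithmic Sobolev inequality in (5), combined with (13), extends from cylinder functions to $g\in\mathbb D^4$ by approximation. It gives
$$\int F^2\log_+(F^2/Z)\,dP\le \operatorname{Ent}_P(F^2)+Z\le CT^{-d}\big(\mathcal E(g)+T^2\big).$$
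Restrict the left side to $\{\chi=1\}$, whose $\eta$-volume is at least $cT^{-d}$. There $\log_+(F^2/Z)\ge\log_+g^2-C$. This proves (15).

**Step 2.** By lower semicontinuity of entropy, we may assume that $f$ is a cylinder function. By homogeneity, we may assume $\|f_R\|_2=1$.

Choose smooth functions $\vartheta_j$ on $\mathfrak g$, $j\ge0$, with the following properties:

- $\sum_j\vartheta_j^2=1$ and $\sum_j|\nabla\vartheta_j|^2\le C$;
- at most two of them are nonzero at any point;
- $\vartheta_j$ is supported in $\{|\xi|\le2^{j+1}\}$, and for $j\ge1$ also in $\{|\xi|\ge2^{j-1}\}$.

Put $g_j=f_R\,\vartheta_j(\beta_1/R)$. Then, pointwise,
$$f_R^2\log f_R^2\le\sum_jg_j^2\log_+g_j^2+f_R^2\log2,$$
$$\sum_j|\nabla g_j|^2\le C|\nabla f|^2+CR^{-2}\beta_*^2f_R^2,\qquad\sum_j(2^{j+1}R)^2g_j^2\le CR^2f^2 .$$
Apply (15) to each $g_j$ with $T=2^{j+1}R$, and sum:
$$\operatorname{Ent}_\mu(f_R^2)\le C\mathcal E(f)+CR^2\|f\|_2^2+CR^{-2}\int\beta_*^2f_R^2\,d\mu .$$
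The entropy is finite because $f_R$ is bounded. For large $R$, (4) bounds the last term by $\frac12\operatorname{Ent}_\mu(f_R^2)+\|f\|_2^2$. The lemma follows. ∎

## 6. The lower bound in Theorem 3 and the spectral gap

**Small sets.** Let $\|f\|_2=1$, $\mu(f\ne0)\le v$ and $L=\log(1/v)$. For $R\ge R_1$, inequality (1), Lemma 7 and Proposition 5 give
$$1\le2\|f_R\|_2^2+\int_{|\beta_1|>R}f^2d\mu\le\frac{2C_1}{L}\big(\mathcal E(f)+R^2\big)+\frac{C(\mathcal E(f)+1)}{R\log(2+R)} .$$
Choose $R^2=L/(8C_1)$. If $v\le v_0$ with $v_0$ small enough, then $R\ge R_1$, and the terms not containing $\mathcal E(f)$ sum to at most $\frac12$. Hence
$$\Lambda(v)\ge c\min\{L,\ R\log(2+R)\}\ge c'\sqrt L\log(2+L)\qquad(v\le v_0).\tag{16}$$
Decrease $v_0$ if necessary, so that $\Lambda(v_0)\ge1$.

**Sets of measure at most one half.** We use a standard truncation (compare [RW]). Let $f\ge0$, $\|f\|_2=1$ and $\mu(f>0)\le\frac12$. Put $K=v_0^{-1/2}$.

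Since $\mu(f>K)\le v_0$, we have $\|(f-K)_+\|_2^2\le\mathcal E(f)$. By the Cauchy–Schwarz inequality and Lemma 6,
$$\|f\wedge K\|_2^2\le2\operatorname{Var}_\mu(f\wedge K)\le2C_\varepsilon\mathcal E(f)+2\varepsilon K^2 .$$
Thus $1\le(2+4C_\varepsilon)\mathcal E(f)+4\varepsilon K^2$. Taking $\varepsilon=1/(8K^2)$ gives $\mathcal E(f)\ge c$.

Since $\mathcal E(|f|)\le\mathcal E(f)$, this proves $\Lambda(\frac12)\ge c$. With (16) and the monotonicity of $\Lambda$, the lower bound in Theorem 3 follows.

Finally, let $f\in\mathbb D$ have median $m$. By locality,
$$\operatorname{Var}_\mu(f)\le\|(f-m)_+\|_2^2+\|(f-m)_-\|_2^2\le\Lambda(\tfrac12)^{-1}\mathcal E(f).$$
This is Theorem 2(a). ∎

## 7. Proof of Talagrand's inequality

**Step 1: bounded densities.** We first show that, for every bounded probability density $g$,
$$W_2^2(g\mu,\mu)\le4C_P\|g-1\|_2^2.\tag{17}$$
In finite dimensions this is a known consequence of the Poincaré inequality. We use Kuwada's Hopf–Lax interpolation, as presented in [BGL, §1].

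Let $\mu^N$ and $g^N\mu^N$ be the images of $\mu$ and $g\mu$ on $M_{N,x}$. Then $\|g^N-1\|_2\le\|g-1\|_2$, and $\mu^N$ satisfies the Poincaré inequality with constant $C_P$.

For a Lipschitz function $\phi$ on $M_{N,x}$, let $\phi_t$ be its Hopf–Lax evolution. It satisfies $\partial_t\phi_t=-\frac12|\nabla\phi_t|^2$ almost everywhere. Put
$$g_t=1+(2t-t^2)(g^N-1)\ge(1-t)^2,\qquad E_t=\int|\nabla\phi_t|^2d\mu^N.$$
For almost every $t\in(0,1)$,
$$\frac d{dt}\int\phi_tg_t\,d\mu^N\le-\tfrac12(1-t)^2E_t+2(1-t)\sqrt{C_PE_t}\,\|g-1\|_2\le2C_P\|g-1\|_2^2 .$$
Integrate in $t$ and use Kantorovich duality. The intrinsic distance of $M_{N,x}$ dominates $\rho_N$. So we obtain couplings $\Pi_N$ of $g\mu$ and $\mu$ with $\int\rho_N^2\,d\Pi_N\le4C_P\|g-1\|_2^2$.

These couplings have fixed marginals and are therefore tight. Each $\rho_N$ is bounded and continuous, and $\rho_N\uparrow\rho$. Any weak limit point thus proves (17).

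**Step 2: spreading out high peaks.** For $z\le0$ and $s\ge0$ we have $\Phi(z-s)\le e^{-s^2/2}\Phi(z)$. Theorem 1 therefore gives, for closed $A$ and $M\ge1$,
$$\mu\big(A^{r_*+\sqrt{2\log M}}\big)\ge\min\{M\mu(A),\tfrac12\}.\tag{18}$$

We also use Strassen's theorem [S] in the following form. Suppose finite measures $\sigma,\tau$ satisfy $\sigma(A)\le\tau(A^r)$ for all closed $A$. Then some measure on the closed set $\{\rho\le r\}$ has first marginal $\sigma$ and second marginal at most $\tau$. (To reduce to equal masses, add to $\sigma$ an atom at a new point related to every path.)

Let $f$ be a probability density with $\mathcal H=\int f\log f\,d\mu<\infty$. Decompose it as
$$f=f\wedge2+\sum_{j\ge1}f_j,\qquad f_j=(f-2^j)_+\wedge2^j,\qquad m_j=\int f_j\,d\mu.$$
We have $\sum_jjf_j\le(f-2)_+\log_2f$. Also
$$(s\wedge2-1)^2+(s-2)_+\log_2s\le C(s\log s-s+1)\qquad(s>0).$$
Hence
$$\|f\wedge2-1\|_2^2+\sum_jjm_j\le C\mathcal H.\tag{19}$$

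Put $\theta_j=2m_j+2^{-j}$ and $s_j=r_*+\sqrt{2j\log4}$. By (18) with $M=4^j$,
$$\int_Af_j\,d\mu\le\min\{2^j\mu(A),m_j\}\le\theta_j\min\{4^j\mu(A),\tfrac12\}\le\theta_j\,\mu(A^{s_j}).$$
By Strassen's theorem, $f_j\mu$ can be transported, over distance at most $s_j$, to a measure $\tilde f_j\mu$ with $0\le\tilde f_j\le\theta_j$.

Since $\sum_j\theta_j\le3$, the function $g=f\wedge2+\sum_j\tilde f_j$ is a bounded probability density. By (19),
$$W_2^2(f\mu,g\mu)\le\sum_js_j^2m_j\le C\mathcal H,\qquad\|g-1\|_2^2\le2\|f\wedge2-1\|_2^2+6\sum_jm_j\le C\mathcal H .$$
Now (17) and the triangle inequality for $W_2$ prove Theorem 2(b). ∎

## 8. The upper bound in Theorem 3

We first confine a loop near the constant loop at low energy cost. We then move it to a long geodesic by right multiplication, which preserves the gradient.

**Lemma 8.** *For $N=2^n$, $n\ge1$, there is a positive cylinder function $u$ such that $\nu=u^2\mu_e$ is a probability measure and*
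$$\operatorname{Ent}_{\mu_e}(u^2)\le CNn,\qquad\mathcal E_e(u)\le CNn,\qquad\mathbb E_\nu\int_0^1|\gamma_t|^2dt\le\frac{Cn}N .$$

*Proof.* Write $y_i=\gamma_{i/N}$ and $z_i=y_{i-1}^{-1}y_i$, where $y_0=y_N=e$. Under $\mu_e$, the vector $(y_1,\dots,y_{N-1})$ has density
$$p=p_1(e)^{-1}\prod_{i=1}^Np_{1/N}(z_i).$$

**Construction.** Let $\psi(y)=\|y-I\|_{\mathrm{HS}}^2=2\operatorname{Re}\operatorname{tr}(I-y)$. This function is smooth, invariant under inversion, and comparable to $|y|^2$.

For $1\le i<N$, let $\lambda_i$ be the largest power of $2$ dividing $i$. Put $i^-=i-\lambda_i$ and $\tau_i=y_{i^-}^{-1}y_i$. The triangular change of variables $y\mapsto\tau$ preserves Haar measure on $G^{N-1}$. Thus
$$q=\prod_{i=1}^{N-1}Z^{-1}e^{-N\psi(\tau_i)},\qquad Z=\int_Ge^{-N\psi}\asymp N^{-d/2},$$
is a probability density. Under it the $\tau_i$ are independent and identically distributed, with $\mathbb E_q\psi(\tau_i)\le C/N$. Set $u=\sqrt{q/p}$.

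Each $y_i$ is a product of $s\le n$ distinct variables $\tau_j$. The matrix $B=\mathbb E_q\tau_1$ is Hermitian with $\|B\|\le1$. Since $1-t^s\le s(1-t)$ on $[-1,1]$,
$$\mathbb E_q\psi(y_i)=2\operatorname{tr}(I-B^s)\le s\,\mathbb E_q\psi(\tau_1).$$
Therefore, for all $i$,
$$\mathbb E_q|y_i|^2+\mathbb E_q|z_i|^2\le Cn/N.\tag{20}$$

**Entropy.** We have $\log q\le CNn$. By (2), $-\log p\le CN+CN\sum_i|z_i|^2$. So (20) gives $\operatorname{Ent}_{\mu_e}(u^2)=\mathbb E_q\log(q/p)\le CNn$.

**Energy.** We have
$$\mathcal E_e(u)\le\tfrac12\mathbb E_q|\nabla\log p|^2+\tfrac12\mathbb E_q|\nabla\log q|^2 .$$
By Section 2.2 and (2),
$$|\nabla\log p|^2\le\frac1N\sum_i|\nabla\log p_{1/N}(z_i)|^2\le C\sum_i(N|z_i|^2+1).$$
By (20), its mean is at most $CNn$.

For the second term, let $(\varphi_a)$ be an $H^1$-orthonormal basis of the real functions that are piecewise linear on the grid and vanish at $0$ and $1$. Let $(v_j)$ be an orthonormal basis of $\mathfrak g$. For $h=\varphi_av_j$, the operator $\partial_h$ is a right-invariant vector field on $G^{N-1}$. Integration by parts for Haar measure gives
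$$\mathbb E_q(\partial_h\log q)^2=-\mathbb E_q\,\partial_h^2\log q=N\sum_i\mathbb E_q\,\partial_h^2\psi(\tau_i).$$
Put $\delta_{a,i}=\varphi_a(i/N)-\varphi_a(i^-/N)$. Under the flow of $\partial_h$, the variable $\tau_i$ follows the geodesic $\varepsilon\mapsto y_{i^-}^{-1}e^{\varepsilon\delta_{a,i}v_j}y_i$. Hence $|\partial_h^2\psi(\tau_i)|\le C\delta_{a,i}^2$. Bessel's inequality gives $\sum_a\delta_{a,i}^2\le\lambda_i/N$. Summing over $a$ and $j$,
$$\mathbb E_q|\nabla\log q|^2\le C\sum_{i=1}^{N-1}\lambda_i=\tfrac12CNn .$$

**Displacement.** Under $\nu$, given the $y_i$, the path consists of Brownian bridges of duration $1/N$. Consider the $i$th bridge at time distance $s\le1/(2N)$ from one of its endpoints. By (2), the probability that it is farther than $r$ from that endpoint is at most
$$\frac{\sup p_{1/N-s}}{p_{1/N}(z_i)}\int_{|y|>r}p_s(y)\,dy\le Ce^{CN|z_i|^2-cNr^2}.$$
Its mean square distance from that endpoint is thus at most $C(|z_i|^2+1/N)$. With (20), this proves the last assertion. ∎

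**Proof of the upper bound.** Fix $x$ and a large $N=2^n$. By the lattice argument of Section 3, there is $\eta\in\mathfrak g$ with $e^\eta=x$ and $N\le|\eta|\le N+C$. Put $\xi=\langle\eta,b_1\rangle$.

For $h\in H_0$, Lemma 4(b) and $\int_0^1\dot h=0$ give
$$\partial_h\xi=\int_0^1\langle\operatorname{Ad}_{\gamma_t}\eta-\eta,\dot h_t\rangle\,dt.\tag{21}$$
So $|\nabla\xi|^2\le C|\eta|^2\int_0^1|\gamma_t|^2dt$. With $u$ and $\nu$ from Lemma 8, it follows that
$$\mathbb E_\nu|\nabla\xi|^2\le CNn.\tag{22}$$
By (4) and Lemma 8, $\mathbb E_\nu|b_1|^2\le CNn$. For large $N$, therefore,
$$\nu\big(|\xi|\le|\eta|^2/4\big)\ge\nu\big(|b_1|\le N/4\big)\ge\tfrac12.\tag{23}$$

Fix $\zeta\in C_c^\infty(-\frac12,\frac12)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-\frac14,\frac14]$. Put $\Theta(s)=e^{s/2}\zeta(s/|\eta|^2)$, and define
$$f_0=u\,\Theta(\xi)\in\mathbb D_e,\qquad f=(u\circ\mathsf R_{-\eta})\,\Theta(\xi-|\eta|^2)\in\mathbb D_x .$$
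By Lemma 4(c), $f\circ\mathsf R_\eta=f_0$ holds $\mu_e$-a.s.

Left and right multiplications commute, and the right side of (21) is unchanged by $\mathsf R_\eta$. Hence $(\nabla f)\circ\mathsf R_\eta=\nabla f_0$ as well. Lemma 4(c) now gives
$$\frac{\mathcal E_x(f)}{\int f^2d\mu_x}=\frac{\int|\nabla f_0|^2e^{-\xi}d\mu_e}{\int f_0^2\,e^{-\xi}d\mu_e}.$$
The denominator on the right is at least $\frac12$, by (23). Since $|\Theta(s)|+|\Theta'(s)|\le Ce^{s/2}$, Lemma 8 and (22) bound the numerator by
$$C\big(\mathcal E_e(u)+\mathbb E_\nu|\nabla\xi|^2\big)\le CNn .$$

Wherever $f\ne0$ we have $\xi\ge|\eta|^2/2$, and so $|b_1|\ge N/2$. By Lemma 4(a), $\mu_x(f\ne0)\le Ce^{-cN^2}$. Thus
$$\Lambda_x\big(Ce^{-cN^2}\big)\le CN\log N\qquad\text{for all large }N=2^n.$$
Given $v\le\frac12$, take the smallest such $N$ with $Ce^{-cN^2}\le v$. Then $N\le C'\sqrt{\log(1/v)}$, and the monotonicity of $\Lambda_x$ completes the proof of Theorem 3. ∎
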